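\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CC{\mathbf{C}}
\def\LL{\mathcal{L}}
\def\Lie{\mathfrak{L}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\dist{\operatorname{dist}}
\def\pf{\noindent\textbf{Proof}\quad}
\begin{document}

\begin{center}{\Large\bf The Top Stratum of Singular Area Minimizing Hypersurfaces}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

Area minimizing hypersurfaces in Euclidean space solve a real analytic equation. One therefore expects their singular sets to resemble analytic varieties. The difficulty is that the radius of analyticity of the hypersurface shrinks to zero towards the singular set.

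In this paper we recover enough of this analyticity to determine the top dimensional part of the singular set, wherever the singularities are modelled on one of the two known minimizing cones in $\R^8$.

\textbf{Singular Sets} \, Let $H^n$ be an area minimizing hypersurface with singular set $\Sigma$. Federer [F] proved $\dim\Sigma\le n-7$. By Simon [Si4] and Naber and Valtorta [NV], $\Sigma$ is rectifiable and has locally finite $(n-7)$-measure. Almgren asked whether singular sets of minimizers can have fractional dimension, [B], Problem 5.4. In smooth ambient metrics they can. Simon [Si5] built stable hypersurfaces whose singular set is a prescribed closed subset of the axis of a cylindrical cone, and Liu [Li] showed that these examples minimize area. A finer description of $\Sigma$ must therefore use the analyticity of the metric.

Two situations near a cylindrical cone are understood. When the singular set has no gaps, Simon [Si3] shows, under an integrability assumption, that it is a $C^{1,\alpha}$-manifold. When a Euclidean hypersurface approaches a strictly minimizing, strictly stable cylinder to infinite order, Sz\'ekelyhidi [Sz1] shows that it equals the cylinder. He also constructs isolated singularities with cylindrical tangent cones, so gaps do occur. The uniqueness of such tangent cones is studied in [Sz2], [FTW] and [U]. These results leave room for Cantor sets of any dimension up to $n-7$.

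Other approaches work around this lack of information. One may perturb $\Sigma$ away, which is possible up to ambient dimension $11$, cf.\ [CMSW]. Lohkamp [L] studies $H\setminus\Sigma$ by means of a regularized curvature radius, the $\langle A\rangle$-distance of a skin transform. We follow the latter idea in that our equations live on the regular part of $H$. From there we measure how the curvature radius fails to reach zero, and we prove a unique continuation theorem for this quantity.

\subsection{General Overview}

\textbf{Smoothing Parameters} \, Suppose $H$ is close to $C\times\R^k$, where $C\subset\R^8$ is a quadratic cone. The cross section of $H$ over $y\in\R^k$ then looks like a moved copy of $C$, displaced normally by about $a(y)\cdot r^{-2}$. Here $r$ is the distance to the tip. Where $a(y)\ne0$, the tip is resolved at the scale $|a(y)|^{1/3}$. Thus the singular set should be the zero set of $a$.

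The resolved tips act back on $H$ with a strength of about $|a|^{4/3}$, so we cannot expect $a$ to be analytic. We show that it has holomorphic approximations whose error is a power, larger than one, of their size.

\textbf{Lie Balls} \, This property alone does not give unique continuation. If the approximations only live on thin complex neighborhoods, it is shared by functions like $\exp(-|y|^{-N})$, for large $N$. We therefore construct them on \emph{almost the entire Lie ball}, the domain to which all harmonic functions on a real ball extend, cf.\ [Sc]. To this end we solve truncated minimal surface equations along steep complex deformations of the axis. The Jacobi operator remains coercive on all of them.

\textbf{Unique Continuation} \, Lie balls are circled domains, so the three circles theorem applies to each approximation. Since we lose almost no radius from one approximation to the next, these inequalities can be chained. The outcome is an alternative. Either $H$ has no gaps at all, or $a$ decays too slowly to vanish on a set of dimension $>k-1$.

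\subsection{Results in the Present Paper}

\textbf{Setup and Notations} \, 1. $H^n$ is the support of a locally mass minimizing integer multiplicity current without boundary in an open subset of $\R^{n+1}$. We assume $n\ge8$ and set $k:=n-7$. Locally, $H$ is the boundary of a perimeter minimizing set, cf.\ [Si1], Ch.37 and [Si2]. Dimension means Hausdorff dimension.

2. The \emph{quadratic cones} of this paper are the cones over the minimal products $S^3\times S^3$ and $S^2\times S^4$ in $S^7$. They are the known singular area minimizing cones in $\R^8$.

3. $\Sigma^{an}\subset\Sigma$ is the set of points near which $\Sigma$ is a real analytic $(n-7)$-dimensional submanifold. It is open in $\Sigma$.

4. $\Sigma^{ex}\subset\Sigma$ is the set of points with a tangent cone congruent to $C\times\R^{n-7}$, for a singular cone $C\subset\R^8$ which is \emph{not} quadratic.

\medskip
\textbf{Theorem 1 (Analytic Top Stratum)} \emph{For any such $H$, in any dimension,}
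\[\dim\big(\Sigma\setminus(\Sigma^{an}\cup\Sigma^{ex})\big)\le n-8.\]

Halavati, Lihn and Spolaor have announced a computer assisted proof of the following statement.
\begin{description}
\item[(Q)] Every singular area minimizing hypercone in $\R^8$ is quadratic.
\end{description}
We know of their draft from Dimler [D], who reports that it awaits independent verification. Theorem 1 does not use (Q). Since (Q) makes $\Sigma^{ex}$ empty, we get the following consequence.

\medskip
\textbf{Theorem 2 (Structure of $\Sigma$)} \emph{Assume} (Q). \emph{Then, for every $H$,}
\begin{itemize}
\item \emph{$\Sigma$ is the disjoint union of a real analytic $(n-7)$-manifold, which may be empty, and a relatively closed set of dimension $\le n-8$.}
\item \emph{$\dim\Sigma$ does not lie strictly between $n-8$ and $n-7$. In particular, in $\R^9$ every non-empty singular set has dimension $0$ or $1$.}
\end{itemize}

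\textbf{Remark 1} \, The bound $n-8$ is sharp, as is seen from the product of $\R^{n-8}$ and the cone over $S^3\times S^4$. By [Si5] and [Li], Theorem 1 fails in smooth Riemannian metrics. We make no assertion about the structure of the strata of dimension $\le n-8$.

\textbf{Remark 2} \, Several tools are borrowed. Proving analyticity through complex parameters is Angenent's device [An], and deforming the real space into a contour is familiar from complex scaling [SZ]. Our weighted spaces are those of edge operators [Mz]. Lemma \ref{trap} is a variant of the non-concentration estimates in [Sz1]. Lemma \ref{prop} is a standard form of the propagation of smallness, cf.\ [LM].

\textbf{Organization of the paper} \, In \textbf{Chapter 2} we invert the Jacobi operator on complex contours. In \textbf{Chapter 3} we construct the holomorphic smoothing parameters. In \textbf{Chapter 4} we derive the unique continuation property and prove Theorem 1.

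\section{Cylinders and Complex Contours}

We fix a quadratic cone with link $S$ and unit normal $\nu$, and we let $\CC\subset\R^8\times\R^k$ be its product with $\R^k$. Points are written $(x,y)$. On $\CC$ we write $x=r\vartheta$ with $\vartheta\in S$. From now on $C$ and $c$ denote positive constants.

The first eigenvalues of $-\Delta_S$ are $0,6,12$, and all others are $\ge15$. The eigenfunctions for $6$ are the $\nu\cdot b$, $b\in\R^8$. Those for $12$ are the $\nu\cdot\Omega\vartheta$, where $\Omega$ ranges over the orthogonal complement $\mathfrak m\subset\mathfrak{so}(8)$ of the symmetry algebra of the cone. The function $r\cdot u$ is a Jacobi field if and only if $\LL_{\mathfrak A}u=0$, where
\[\LL_{\mathfrak A}:=(r\p_r)^2+7r\p_r+r^2\Delta_y-\mathfrak A,\qquad \mathfrak A=-\Delta_S-12 .\]
For functions independent of $\vartheta$ the indicial roots are $-3$ and $-4$.

We write $|u|_m(r,y)$ for the $C^{m,1/2}$-norm of $u(rr',\vartheta,y+ry')$ on $\{|r'-1|,|y'|\le1/10\}\times S$.

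\subsection{The Jacobi Operator on Contours}

We work on $0<r\le2$ with $y$ in the torus $\R^k/8\mathbb Z^k$.

\begin{definition}\textbf{(Contours)} \, Let $\Lambda\ge2$. A \textbf{contour} is a map
\[\Gamma(r,y)=y+i\cdot f(r,y)\cdot e,\]
where $e\in\R^k$ is a unit vector and $f$ is a smooth real function supported in $\{r^2+|y|^2<1\}$. We require that $f$ is independent of $r$ for $r\le1/\Lambda$ and that
\[|f|_{C^4}\le\Lambda,\qquad|\nabla^\perp f|\le1-1/\Lambda .\]
Here $\nabla^\perp$ is the gradient with respect to $r$ and the part $y^\perp$ of $y$ orthogonal to $e$.
\end{definition}

The slope $\p_ef$ may be large. On $\Gamma$, each derivative $\p_l$ with respect to $r$ or $y$ is replaced by
\[D_l:=\p_l-\frac{i\,\p_lf}{1+i\,\p_ef}\,\p_e .\]
This is the chain rule for the restriction to $\Gamma$ of a function holomorphic in $y$.

\begin{proposition}\label{lin}\textbf{(Weighted Inverses)} \, Let $\mathfrak A$ be the constant $8$, or the restriction of $-\Delta_S-12$ to a sum of eigenspaces. Let $m_0$ be its least eigenvalue. Assume
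\[0\le\mu<1,\qquad\gamma-\mu>-7/2,\qquad\gamma^2+7\gamma<m_0,\]
and set $W=r^\gamma(r+d(y))^{-\mu}$ for a $1$-Lipschitz function $0\le d\le1$.

Then, on any contour and for $|\phi|_0\le W$, the problem $\LL_{\mathfrak A}u=\phi$, $u|_{r=2}=0$ has a unique solution with $u=O(W)$. It satisfies $|u|_2\le C\cdot W$, with $C=C(n,\Lambda,\gamma,\mu)$.
\end{proposition}

\pf \textbf{Step 1 (Coercivity)} \, Set $\jmath=1+i\p_ef$. The $D_l$ are divergence free for the density $\jmath$. A direct computation gives
\begin{equation}\label{coer}
\operatorname{Re}\Big(\jmath\sum_lD_lu\,D_l\bar u\Big)=|\nabla^\perp u|^2+\frac{1-|\nabla^\perp f|^2}{|\jmath|^2}\,|\p_eu|^2 .
\end{equation}
Thus the operator is strongly elliptic, and local Schauder estimates hold. Let $u=O(r^{\gamma-\mu})$ solve the homogeneous problem. We test with $\jmath r^6\bar u$, which is allowed since $\gamma-\mu>-7/2$, and take real parts. This gives $\int r^8|\p_ru|^2\le12\int r^6|u|^2$. The constant in the corresponding Hardy inequality is $49/4>12$. Hence $u=0$.

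\textbf{Step 2 (Liouville Property)} \, Freeze $\nabla f$ at a point with $r=0$. Let $u$ solve the resulting homogeneous equation on $(0,\infty)\times S\times\R^k$, with
\[|u|\le Cr^\gamma\big(1+(1+|y|)/r\big)^\mu .\]
We claim $u=0$. We project to an eigenfunction of $\mathfrak A$ and take the Fourier transform in $y$. By (\ref{coer}), the symbol $q(\xi)$ of $-\sum D_{y_l}^2$ avoids $(-\infty,0]$ for $\xi\neq0$.

On $\xi\ne0$, the transform is thus $r^{-7/2}$ times a combination of the modified Bessel functions $I$ and $K$ of $r\sqrt{q(\xi)}$. Our assumptions place $\gamma-\mu$ and $\gamma$ strictly between the indicial roots. So the bound for $r\to0$ excludes $K$. The polynomial bound for $r\to\infty$ excludes $I$, because $\operatorname{Re}\sqrt q>0$. Hence $u$ is a polynomial in $y$, and it has degree $0$ since $\mu<1$. The two remaining powers of $r$ violate the bound.

\textbf{Step 3 (Estimate and Existence)} \, If the estimate fails, we find data with $\sup|u_i|/W_i=1$ and $\sup|\phi_i|_0/W_i\to0$. Choose $(r_i,y_i)$ where $|u_i|\ge W_i/2$. If $r_i\not\to0$, a limit contradicts Step 1. If $r_i\to0$, a limit of the rescalings around $(r_i,y_i)$ contradicts Step 2.

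For $f=0$ we solve the equation by separation of variables and approximation. The method of continuity along $s\cdot f$, $s\in[0,1]$, gives the general case. \qed

\subsection{Trapping}

\begin{lemma}\label{trap} For $\beta\in(3,7/2)$ there are $\lambda_0,C>0$ with the following property. Let $H$ be a minimizing boundary near the tube $\{|x|\le1,|y|\le L\}$, $L\ge2$. Assume $\dist(\cdot,\CC)\le E$ on the part of $H$ in this tube with $|x|\ge\lambda_0$. Then
\[\dist(\cdot,\CC)\le C(E+e^{-L})\,|x|^{1-\beta}\quad\text{on }H\cap\{|x|\le1,|y|\le1\}.\]
\end{lemma}

\pf Quadratic cones are strictly stable and strictly minimizing, cf.\ [HS], [La]. Hence the cone and its Hardt--Simon leaves are the level sets of a function $T(x)$, homogeneous of degree $3$, with $|T|$ comparable to $|x|^2\dist(\cdot,\CC)$.

It suffices to show that $|T|\,|x|^{\beta-3}e^{-|y|}$, restricted to $H$ in the tube, has no positive maximum at a point with $|x|<\lambda_0$ and $|y|\le L-1$. Otherwise we rescale around a sequence of such maxima with $|x_i|\to0$. We get minimizers with $|T|\le(1+o(1))t_i|x|^{3-\beta}$ locally, where the value $|T|=t_i$ is attained at a point with $|x|=1$, $y=0$.

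If $t_i\to0$, they converge to $\CC$. Their heights, divided by $t_i$, subconverge to a non-zero Jacobi field of size $O(r^{1-\beta})$. This contradicts Step 2 above.

If $t_i\to t>0$, then $|T|$ has a finite positive supremum on the limit, and $T\to0$ as $|x|\to\infty$. After translations in $y$, a further limit touches the cylinder over a leaf from one side. By the maximum principle it contains this cylinder, which contradicts the decay of $T$. \qed

\section{Holomorphic Smoothing Parameters}

\subsection{Gaps and Moving Cylinders}

Let $H$ be a minimizing boundary in $B_{100}$ and let $\ve>0$ be small.

\begin{definition}\textbf{(Gap Width)} \, $H$ is \textbf{$\ve$-cylindrical} at $(r,y)$ if, for some \textbf{center} $x$ with $|x|\le1$, the sets $r^{-1}(H-(x,y))$ and $\CC$ lie within distance $\ve$ of each other in $B_{10}$. The \textbf{gap width} $\sigma(t)$ is the infimum of the $\rho$ such that this holds for all $r\in[\rho,2]$ and $|y|\le t$.
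\end{definition}

We assume that $\sigma(1)$ is small and that $0$ is a center for $(1,0)$. By the regularity theory, the rescaled $H$ is a smooth graph over $\CC$ away from the axis, with norms $O(\ve)$. So centers are unique up to $O(\ve r)$, and they move by $O(\ve r)$ between neighboring points and scales. In particular, the singular points lie within $C\sigma(t)$ of a Lipschitz graph over $\{|y|\le t\}$.

We write $H\to\CC$ when the distance of $H$ from $\CC$ in $B_{100}$ tends to zero, while all other parameters, including $\ve$, remain fixed. The symbol $o(1)$ refers to this limit.

\textbf{Coordinates} \, For a small linear map $\tau:\R^k\to\R^8$, let $R_1(\tau)$ be the shortest rotation taking $\R^k$ to the graph of $\tau$. Set $R(\Omega,\tau)=R_1(\tau)e^\Omega$. We consider immersions
\begin{equation}\label{imm}
(r,\vartheta,y)\mapsto(b,y)+r\cdot R(\Omega,\tau)(\vartheta+w\nu,0).
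\end{equation}
Here $b\in\R^8$, $\Omega\in\mathfrak m$ and $\tau$ are functions of $(r,y)$. The function $w(r,\cdot,y)$ is orthogonal to the eigenspaces for $6$ and $12$, and $w_1(r,y)$ denotes its mean value on $S$. We encode these data as
\[U=(u,\tau),\qquad u=w+\nu\cdot b/r+\nu\cdot\Omega\vartheta .\]

Set $P=(\Omega,\tau)$. Let $Z=Z(U)$ be the following list of scaling invariant quantities, which is linear in $U$:
\begin{itemize}
\item $w$, and the scaled first and second derivatives of $w$, $\Omega$ and $\tau$,
\item $\p_rb$, \ $\p_yb-\tau$ \ and \ $r\p^2b$.
\end{itemize}
The equation $Z=0$ describes the rigidly moved copies of $\CC$.

We require that $r$ times the mean curvature of (\ref{imm}) vanishes, and we add the gauge condition $\LL_8\tau+8\p_yb=0$. Together they form a system
\[F(P,Z)=0,\qquad\text{with }F\text{ analytic near }0\text{ and }F(P,0)=0 .\]
Its linearization $\mathbf LU:=F_Z(0,0)Z=(\LL_{\mathfrak A}u,\ \LL_8\tau+8\p_yb)$ is triangular. So Proposition \ref{lin} inverts it.

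We also need the linearization $F_Z(P,0)Z$ at a moved cylinder. There, variations of $b,\Omega,\tau$ have normal components in the eigenspaces for $6$ and $12$. Hence $w$ decouples from the other unknowns. It is subject to $\LL_{\mathfrak A}$, with $\Delta_y$ replaced by the Laplacian of the constant metric $g(\tau)=1+\tau^T\tau$.

\begin{lemma}\label{gauge} On $\{(r,y)\mid|y|\le1,\ \sigma(|y|)<r<2\}$, $H$ has a parametrization $U_H$ with $F(P,Z)=0$ and $|P|+|Z|_0\le C\ve$. For $H\to\CC$, we have $U_H\to0$ locally in $\{r>0\}$.
\end{lemma}

\pf For given $(r,y)$ and a given small value of $\tau$, the implicit function theorem determines $b,\Omega,w$ so that (\ref{imm}) lies in $H$ and $w$ satisfies its orthogonality conditions. This works on a neighborhood of our region of width comparable to $r$.

For an exact translate of $\CC$, the central symmetry shows that $b(r,y,\tau)$ is constant. Thus $\p_yb=O(\ve)$ and $\p_\tau b=O(\ve r)$, with the corresponding bounds for higher derivatives. Let $\psi$ be a cut-off for the neighborhood with bounded scaled derivatives. By Proposition \ref{lin}, with $\gamma=\mu=0$, the equation
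\[\LL_8\tau+8\psi\,\p_y\big[b(r,y,\tau(r,y))\big]=0\]
is solved by a contraction, with $|\tau|_2\le C\ve$. For $H\to\CC$, any limit is a bounded solution of $\LL_8\tau=0$, so it vanishes. \qed

\subsection{Truncated Equations}

\textbf{Constants} \, We fix $\eta,t_*\in(0,1/10]$ and consider radii $t\in[t_*,1]$. We then choose, in this order, a large $\Lambda$ and small numbers $\rho_0,\lambda,\ve_1,\ve',\ve$. The constants $C$ may depend on the choices up to $\lambda$. They do not depend on $\ve_1\gg\ve'\gg\ve$. We set $\rho_j=\lambda^j\rho_0$ and $\beta_0=61/20$.

Let $\sigma$ be a small number with $\sigma>\sigma(t)$. When $\sigma(t)>0$ we take $\sigma=2\sigma(t)$. We multiply $U_H$ by a product cut-off which equals $1$ on $\{|y|\le(1-\eta)t,\ r\le1\}$ and is supported in $\{|y|<t,\ r<2\}$. This gives $\bar U$, defined for $r\ge\sigma$. The function $\phi:=F(P(\bar U),Z(\bar U))=O(\ve)$ vanishes where the cut-off equals $1$.

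Let $\chi_\rho(r)$ be a cut-off which is $0$ for $r\le\rho$ and $1$ for $r\ge2\rho$. We consider contours with $f$ supported in the half ball of radius $(1-2\eta)t$. On them, the \emph{equation of level} $\rho\in[\sigma,\rho_0]$ is
\begin{equation}\label{level}
\chi_\rho\,F(P,Z)+(1-\chi_\rho)\,F_Z\big(P(\rho,y),0\big)Z=\chi_\rho\,\phi,\qquad U|_{r=2}=0 .
\end{equation}
The \emph{core} $\{r\le\rho\}$ thus carries the Jacobi equation of the cylinder seen at the scale $\rho$. We call $U$ \emph{small} if $|U|_2=O(r^{-\beta_0})$ and
\[|P|<\ve_1\ \text{ for }r\ge\rho,\qquad|Z|_0<\ve_1(1+\rho/r)^{\beta_0}.\]

On the convex set of small $U$, the derivative of (\ref{level}) differs from $\mathbf L$ by an operator of norm $O(\ve_1)$. This holds for all the weights
\begin{equation}\label{weights}
r^{-\beta}(r+d)^{-\mu},\qquad\beta\in\{\beta_0,\tfrac{13}4\},\quad0\le\mu\le\tfrac15,\quad d(y):=\big((1-\eta)t-|y|\big)_+ .
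\end{equation}
Consequently, small solutions are unique. Approximate solutions can be corrected by a contraction. And the difference of two small functions solves a \emph{linear} equation for which the estimates of Proposition \ref{lin} hold in all these weights.

\textbf{The Real Solution} \, Let $\bar U^\rho$ arise from $\bar U$ by smoothly freezing $b,\Omega,\tau,w$ in the variable $r$, between $2\rho$ and $\rho$. For $f=0$ it solves (\ref{level}) up to an error $O(\ve)$ supported in $\{r\le2\rho\}$. So the real contour carries a solution $U$ at every level, and
\begin{equation}\label{real}
|U-\bar U^\rho|_2\le C\ve(\rho/r)^\beta\quad\text{for }\beta=\beta_0,\tfrac{13}4 .
\end{equation}

For a small solution of level $\rho$ we define
\[z(y):=\sup\{(r/\rho)^{\beta_0}|Z|_0(r,y')\mid r\le4\rho,\ |y'-y|\le4\rho\}.\]
We let $z^+$ be the same expression with $\lambda\rho$ in place of $\rho$.

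\begin{lemma}\label{core}\textbf{(Core Estimates)} \, The \textbf{trace} $a(y):=\lim_{r\to0}r^3w_1(r,y)$ exists, and
\[|a|\le C\rho^3z,\qquad z^+(y)\le\lambda^{1/4}z(y)+C\rho^{-3}\sup_{|y'-y|\le4\rho}|a(y')| .\]
These estimates remain valid after we subtract a constant multiple of $r^{-3}$ from $w$. If $U'$ is a small solution of the same level, or of level $\lambda\rho$, then
\[|a-a'|\le C\rho^3\big(\sup(r/\rho)^{\beta_0}|U-U'|_2+z^2\big),\]
with the supremum taken as in the definition of $z$. For equal levels the term $z^2$ is absent.
\end{lemma}

\pf We scale to $\rho=1$. In the core, $q=r^3w_1$ solves
\[\p_r^2q+\tfrac2r\,\p_rq+g^{lm}D_lD_mq=0,\qquad g=g(\tau(1,y))\in C^{2,1/2}.\]
This is a strongly elliptic equation for a radial function on $\R^3\times\R^k$. Since $|q|_2=O(r^{-1/20})$, it holds weakly across $r=0$. So $|q|_{C^4}\le Cz$ in the interior. This gives the bound for $a$. The equation for $q-q'$ gives the bound for $a-a'$.

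The equation expresses the $3$-jet of $q$ along $r=0$ by derivatives of $a$. By interpolation, this jet is bounded by $\lambda^5z+C\sup|a|$. Hence $w_1$ contributes at most $C_*\lambda z+C\sup|a|$ to $z^+$, where $C_*$ is independent of $\lambda$.

For the other unknowns we subtract a moved cylinder. This leaves $Z$ unchanged and gives $|U|_2\le C_*z\,r^{-\beta_0}$ locally. By Proposition \ref{lin}, they are then within $C\ve_1z\,r^{-\beta_0}$ of a local solution of $\mathbf LU=0$.

For such a solution, $b$ and $\Omega$ solve homogeneous elliptic equations on $\R^7\times\R^k$ and $\R^9\times\R^k$. They have finite energy, so they are smooth and contribute $C_*\lambda z$. The function $w-w_1$ solves a homogeneous equation with $m_0\ge3$, and $\LL_8(\tau-D_yb)=O(zr^2)$. Commutators with cut-offs gain a factor $r$. Repeated use of Proposition \ref{lin} therefore bounds both functions by $C_*z\,r^{1/3}$.

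We finally choose $\lambda$ with $C_*\lambda^{1/3}\ll\lambda^{1/4}$ and $\lambda^{1/20}\le1/2$, and then $\ve_1$. \qed

\begin{lemma}\label{holo}\textbf{(Holomorphy)} \, Let $\Gamma_s$ be a path of contours, starting at the real one, which all carry small solutions of level $\rho$. Then the values $U_{\Gamma_s}(r,\cdot,y)$ arise from the real solution by analytic continuation in $y$ along $s\mapsto\Gamma_s(r,y)$. The same holds for the traces. In particular, the solution is unchanged at points where the contours remain real.
\end{lemma}

\pf The equation makes sense for $\C^k$-valued maps $\Gamma$ that are $C^4$-close to a contour, and it depends holomorphically on $\Gamma$. We only allow perturbations which are supported off the support of $\phi$ and are independent of $r$ for $r\le4\rho_0$. By the implicit function theorem, $\Gamma\mapsto U_\Gamma$ is holomorphic.

For real reparametrizations $\Psi$ of $y$ of this type, uniqueness gives $U_{\Gamma\circ\Psi}=U_\Gamma\circ\Psi$. We differentiate this identity and get
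\[\dot U=\dot\Gamma\cdot D_yU\]
for all $\dot\Gamma=\p_y\Gamma\cdot\xi$ with $\xi$ real. By complex linearity it holds for all $\dot\Gamma$.

So, locally in $\Gamma$, the value $U_\Gamma(r,\cdot,y)$ only depends on $r$ and on the point $\Gamma(r,y)$. The perturbations $\Gamma+\zeta\chi$, with $\zeta\in\C^k$ and a cut-off $\chi$, show that this dependence is holomorphic. \qed

In the following we also count real reparametrizations of contours as contours.

\subsection{Descent through the Scales}

The first mode grows towards the axis, so (\ref{level}) need not have small solutions on a complex contour. We show that this growth is the only obstruction.

\begin{proposition}\label{desc}\textbf{(Complex Gap Width)} \, Let $\G$ be a path connected family of contours as above, containing the real one. There is a level $h=\rho_J\ge\sigma$ with the following properties.
\begin{enumerate}
\item Each contour in $\G$ carries small solutions $U_j$ of level $\rho_j$, for $j\le J$. Their traces satisfy $|a_j|\le\ve'\rho_j^3$ for $j<J$.
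\item Either $\lambda h<\sigma$, or $|a_J|>\ve'h^3$ at some point of some contour.
\item For $|y|\le(1-2\eta)t$ we have $z_j\le C(\rho_j^{1/10}+(h/\rho_j)^2)$, and
\begin{equation}\label{incr}
|U_{j+1}-U_j|_2\le s_j\,(\rho_j/r)^{13/4},\qquad|a_{j+1}-a_j|\le s_j\,\rho_j^3,
\end{equation}
where $s_j:=C(\ve+\ve'^2)\big(\rho_j^{1/5}+(h/\rho_j)^4\big)$.
\end{enumerate}
\end{proposition}

\pf A contraction gives $U_0=O(\ve)$. Assume that (1) holds for some $J$. Assume also, inductively, that the bounds defining smallness hold for $U_0,\dots,U_{J-1}$ with $C\ve'$ in place of $\ve_1$. We prove the same bound for $U_J$, together with (3). If (2) fails, Step 1 then gives a small solution $U_{J+1}$, and the induction continues.

\textbf{Step 1 (Increments)} \, We insert $U_j$ into the equation of level $\rho_{j+1}$. The error is supported in $\{r\le2\rho_j\}$. There, both equations agree with $F_Z(P(\rho_j,y),0)Z$ up to terms \emph{quadratic} in $z_j$. So the error is at most
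\[C\big(z_j^2+\ve\cdot1_{\{d\le\rho_j\}}\big)(\rho_j/r)^{\beta_0}.\]
Set $\varpi_j=\rho_j/(\rho_j+d)$. Suppose the bracket is at most $B_j(y):=B'\varpi_j^\mu+B''$, for constants $B',B''$ and $\mu\le1/5$. We split the error accordingly and use the weights (\ref{weights}) and Lemma \ref{core}. This gives
\begin{equation}\label{Bj}
|U_{j+1}-U_j|_2\le CB_j(\rho_j/r)^\beta,\qquad|a_{j+1}-a_j|\le CB_j\rho_j^3 .
\end{equation}
In particular $|a_J|\le C\ve'h^3$.

\textbf{Step 2 (Two-sided Decay)} \, Set $\omega_j=\varpi_j^{1/10}+(h/\rho_j)^2$ and $X=\max_{j\le J}\sup_yz_j/\omega_j$. Since $z_j\le C\ve_1$, we may take $B_j=C(\ve_1X+\ve)\omega_j$. We sum the increments of the traces \emph{backwards} from $J$ and get
\[|a_j|\le C(\ve'+\ve_1X)\rho_j^3\omega_j .\]
Now we use Lemma \ref{core} and (\ref{Bj}) \emph{forwards}:
\[z_{j+1}\le\lambda^{1/4}z_j+C(\ve'+\ve_1X)\omega_j .\]
As $\omega_j\le\lambda^{-1/10}\omega_{j+1}$, this gives $X\le C(\ve'+\ve_1X)$. Hence $X\le C\ve'$.

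We may therefore take $B_j=C(\ve+\ve'^2)(\varpi_j^{1/5}+(h/\rho_j)^4)$ in (\ref{Bj}). This proves (3).

\textbf{Step 3 (Smallness)} \, For $|y|\le(1-2\eta)t$ we have $\sum_{j\le J}\omega_j\le C$. Summation of (\ref{Bj}) gives $|Z(U_J)|_0\le C\ve'\omega_j$ at the scale $\rho_j$. Integration in $r$ then gives $|P(U_J)|\le C\ve'$. For the remaining $y$, Lemma \ref{holo} shows that $U_J$ is the real solution, and (\ref{real}) applies. \qed

We call $h$ the \emph{complex gap width} of $\G$. It can only increase with $\G$. For $H\to\CC$ we have $h\to0$, since each fixed $U_j$ tends to zero by Lemma \ref{gauge}.

We sum (\ref{incr}). For $j\le J$, and with suprema over $\G$ and $|y|\le(1-2\eta)t$, we get
\begin{equation}\label{size}
\sup|a_j|\le C\ve'h^3+C(\ve+\ve'^2)\rho_j^{16/5},\qquad h^3\le C\big(\sigma^3+(\sup|a_j|+\rho_j^{16/5})/\ve'\big).
\end{equation}
In the second inequality the supremum may be restricted to non-real points, because the real solution has $|a_J|\le C\ve h^3$.

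We also apply the proposition to the real contour alone. Then $h$ is comparable to $\sigma$, and (\ref{real}) compares $U_J$ with $U_H$. For $|y|\le(1-2\eta)t$ and $r$ comparable to $\rho_j\ge\sigma$, we obtain
\begin{equation}\label{decay}
|Z(U_H)|_0\le C\big(r^{1/10}+(\sigma/r)^2\big),\qquad|U_H-U_j|_2\le C\big(r^{1/5}+(\sigma/r)^{13/4}\big).
\end{equation}
From now on $C$ may also depend on $\ve'$ and $\ve$.

\subsection{Smoothing Parameters on Lie Balls}

The Lie norm on $\C^k$ is given by
\[\|y+iv\|^2=|y|^2+|v|^2+2|y\wedge v| .\]
It is a complex norm which extends the Euclidean one. Its ball of radius $t$ is the \emph{Lie ball} $\Lie(t)$. Let $\F_t$ be the family of all contours $y+ife$ with $f$ supported in the half ball of radius $(1-2\eta)t$.

We have
\[\|y+ife\|^2=(y\cdot e)^2+(|y^\perp|+|f|)^2 .\]
Since $|\nabla^\perp f|<1$, the non-real points of the contours in $\F_t$ lie in $\Lie(t)$. Conversely, each point in the closure of $\Lie((1-3\eta)t)$ has the form $\Gamma(0,y)$ for such a contour. To see this, we smooth the function
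\[\Big(\sqrt{(\tilde t^{\,2}-(y\cdot e)^2)_+}-|(r,y^\perp)|\Big)_+,\qquad\tilde t=(1-\tfrac52\eta)t,\]
and multiply it by a suitable factor less than one. By compactness, a single $\Lambda=\Lambda(n,\eta,t_*)$ suffices. This is our choice of $\Lambda$.

\begin{definition}\textbf{(Smoothing Parameters)} \, Let $\sigma(t)>0$. We let $h(t)$ be the complex gap width of $\F_t$. We set $a^t:=a_j$, where $\rho_j$ is the last level with $\rho_j\ge h(t)^{39/40}$.
\end{definition}

By Lemma \ref{holo}, $a^t$ continues analytically along the segments from $y$ to $y+iv$. Thus it is a holomorphic function on $\Lie((1-3\eta)t)$. We fix the numbers
\[p:=1+\tfrac1{600},\qquad\kappa:=(p-1)/20 .\]
We let $\Sigma_*$ be the set of points with $|x|\le1$ at which the density of $H$ is at least that of $\CC$ at $0$.

\begin{proposition}\label{par} Let $t_*\le t'\le(1-4\eta)t$, $\sigma(t')>0$ and $h=h(t)$. If $H$ is sufficiently close to $\CC$, then
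\begin{enumerate}
\item $|a^t|\le Ch^3$ on $\Lie((1-3\eta)t)$,
\item $h(t')\le Ch$, and $|a^{t'}-a^t|\le h^{3p}$ on $\Lie((1-3\eta)t')$,
\item $h(t')^3\le h^{-3\kappa}\cdot\max\big\{\sup_{\Lie(t')}|a^t|,\ h^{3p}\big\}$,
\item $|a^t(y)|\le h^{3p}$ for all $(x,y)\in\Sigma_*$ with $|y|\le t'$.
\end{enumerate}
The bound $h(t')\le Ch$ also holds when $h$ is the complex gap width of $\F_{t'}$ formed with the cut-off for the radius $t$.
\end{proposition}

\pf Let $\rho=\rho_j$ be the level defining $a^t$. Since $\rho^{16/5}\le Ch^{3.12}$, (1) follows from (\ref{size}).

\textbf{Step 1 (Change of the Ball)} \, Let $U_l$ and $U_l'$ be solutions of level $\rho_l$ on a contour in $\F_{t'}$, formed with the cut-offs for $t$ and for $t'$. Choose a product cut-off $\chi$, supported where both of these equal $1$, with $\chi=1$ on $\{|y|\le(1-2\eta)t',\ r\le1-2\eta\}$.

Where $\nabla\chi\ne0$, both solutions are the real ones. There (\ref{real}) bounds their difference by $C\ve(\rho_l/r)^{13/4}$. The commutator with $\chi$ gains a factor $r$. So the estimate with the weight $r^{-\beta_0}$ gives
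\[|\chi(U_l-U_l')|_2\le C\ve\rho_l^{13/4}r^{-\beta_0},\qquad\text{and hence}\qquad|a_l-a_l'|\le C\ve\rho_l^{16/5}.\]
By (\ref{size}) and induction on $l$, the descent for $t'$ does not stop above the level $\rho$. The second inequality in (\ref{size}) now gives
\begin{equation}\label{hprime}
h(t')^3\le C\Big(\sigma(t')^3+\sup_{\Lie(t')}|a^t|+\rho^{16/5}\Big)\le Ch^3 .
\end{equation}
Here we only need the supremum over the contours in $\F_{t'}$, which also proves the last assertion. The remaining increments between the levels of $a^t$ and $a^{t'}$ add up to at most $Ch^{3+1/40}$, by (\ref{incr}). This proves (2).

\textbf{Step 2 (Shape of $H$ at the Scale $\rho$)} \, Fix a real $y_0$ with $|y_0|\le t'$ and set $\alpha=a^t(y_0)$. For $l\le j$ and $|y-y_0|\le4\rho_l$, (\ref{incr}) and the Cauchy estimate for $a^t$ give
\[|a_l(y)-\alpha|\le C\big(\rho_l^{16/5}+h^4/\rho+\rho_lh^3\big).\]
We subtract $\alpha r^{-3}$ from $w$ and iterate Lemma \ref{core} at $y_0$, using (\ref{Bj}). Near $(\rho,y_0)$, $Z(U_j)$ then differs from the list $Z$ of $w=\alpha r^{-3}$ by at most
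\[C\big(\rho^{1/5}+(h/\rho)^4+h^3/\rho^2\big).\]
By (\ref{decay}), the same holds for $U_H$, with the additional error $C(h/\rho)^{13/4}$. All these errors are $O(h^{3+1/160}\rho^{-3})$.

This argument also applies at the points within distance $L\rho$ of $y_0$, for $L=\log^2h$. We integrate $Z$ and rescale by $\rho^{-1}$. For any fixed $\lambda_1>0$, on the tube $\{\lambda_1\le|x|\le1,\ |y|\le L\}$, $H$ is then the graph of
\begin{equation}\label{shape}
\alpha\rho^{-3}r^{-2}+o\big(h^{3p}\rho^{-3}\big)
\end{equation}
over one moved cylinder $\CC'$. Here we use $3p=3+1/200$, which absorbs the powers of $L$. By (\ref{decay}) and the last part of Lemma \ref{gauge}, $\CC'$ is rotated against $\CC$ by an angle $o(1)$.

\textbf{Step 3 (Gap Width)} \, We apply Lemma \ref{trap} with $E=C(|\alpha|+h^{3p})\rho^{-3}\ge h$ and with $1-3/\beta<\kappa$. It shows that $H$ remains $\ve$-cylindrical over $y_0$ down to the scale $C\rho E^{1/\beta}$. Note that $\CC'$ is also close to $H$ at these scales, since $H$ separates the two sides of the trapping region. Hence
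\[\sigma(t')^3\le Ch^{-\kappa}\Big(\sup_{|y|\le t'}|a^t|+h^{3p}\Big).\]
With (\ref{hprime}), this gives (3).

\textbf{Step 4 (Singular Points)} \, Suppose $X_0\in\Sigma_*$ lies over $y_0$ and $|\alpha|>h^{3p}$. Set $E=|\alpha|\rho^{-3}$. In the rescaled picture, $X_0$ is within $o(1)$ of the axis of $\CC'$. Lemma \ref{trap} gives $\int_{H\cap B_1}\dist^2(\cdot,\CC')\le CE^2$.

We recall Simon's estimate [Si3], Theorem 3.1. If $H$ is sufficiently close to the cylinder $\CC'$ in $B_1$, and $X_0\in B_{1/2}$ has at least the density of its axis, then
\[\int_{H\cap B_{1/2}}\frac{\dist^2(X,\CC')}{|X-X_0|^{n-1/2}}\le C\int_{H\cap B_1}\dist^2(X,\CC').\]
This estimate makes no assumption about gaps. By (\ref{shape}), the points at distance about $\lambda_1$ from $X_0$ contribute at least $c\lambda_1^{-7/2}E^2$ to the left hand side. For a small fixed $\lambda_1$ this is a contradiction. \qed

\section{Unique Continuation along the Axis}

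We set $g(t):=\log(1/\sigma(t))$. The constants $c_0,c_1,C_0,C_1$ of this chapter depend only on $n$. It is essential that they do not depend on $\eta$.

\subsection{From Real to Complex Smallness}

\begin{lemma}\label{rc} There is a $c_1>0$ so that, for $H$ sufficiently close to $\CC$,
\[h(t')\le\sigma(t)^{c_1}\qquad\text{whenever }t_*\le t'\le c_1t\text{ and }\sigma(t')>0 .\]
If $\sigma(t)=0$, the singular set over $\{|y|<t/2\}$ is the graph of a real analytic map.
\end{lemma}

\pf Fix a bump function $f_0$, supported in the half ball of radius $3t/4$ and equal to $t/100$ on that of radius $t/2$. We take it independent of $r$ for $r\le t/10$, with $|\nabla f_0|\le1/10$. For $\zeta$ in the closed upper half of the unit disc, $y+\zeta f_0e$ is a reparametrized contour. For real $\zeta$ it is the real contour.

For $s\in[0,1]$, let $\G_s$ consist of these maps, for all $e$ and all $\zeta$ in the closure of the set where the semicircle has harmonic measure $\le s$. Let $e^{-N(s)}$ be the complex gap width of $\G_s$, and let $J(s)$ be its level. For $u\in[0,s]$ set
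\[\Psi_s(u):=-\tfrac13\log\sup_{\G_u}|a_{J(s)}| .\]
By the three lines theorem, $\Psi_s$ is concave and non-increasing. Let $N(s)\le\frac12\log(1/\sigma)$. Then (\ref{size}), applied to $\G_u$, gives
\[\min\{\Psi_s(u),\,1.05N(s)\}=\min\{N(u),\,1.05N(s)\}+O(1).\]

We start from $s_0=1$, where $N(s_0)\to\infty$ for $H\to\CC$. As long as $N(s_i)\le\frac12\log(1/\sigma)$, we define $s_{i+1}$ by $\Psi_{s_i}(s_{i+1})=1.02N(s_i)$. Then $N(s_{i+1})=1.02N(s_i)+O(1)$. The concavity of $\Psi_{s_i}$ at $s_i,s_{i+1},s_{i+2}$ shows
\[s_i-s_{i+1}\le(s_{i+1}-s_{i+2})/1.01 .\]
So all but an absolute number of the final $s_i$ exceed $1/2$. Hence $N(1/2)\ge c\log(1/\sigma)$ for an absolute constant $c$.

The family $\G_{1/2}$ sweeps out all segments from $y$ to $y+iv$ with $|y|\le t/2$ and $|v|\le ct$. By Lemma \ref{holo}, the descent for $\F_{t'}$, with $t'\le ct$, runs at least as long as that for $\G_{1/2}$. The last assertion of Proposition \ref{par} gives the first claim.

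If $\sigma(t)=0$, the number $\sigma$ is arbitrary, and the descent for $\G_{1/2}$ never stops. The functions $b(U_j)(\rho_j,\cdot)$ are then holomorphic on a fixed neighborhood of $\{|y|<t/2\}$. Consecutive ones differ by $O(\rho_j)$. Their holomorphic limit is the limit of the centers, and its graph is the singular set. \qed

\begin{lemma}\label{prop} Let $k-1<s\le k$. Let $\mathfrak n$ be a probability measure on $B_2\subset\R^k$ with $\mathfrak n(B_r)\le Mr^s$ for all balls $B_r$. There is a $\theta(k,s,M)>0$ with the following property. If $a$ is holomorphic on $\Lie(20)$, $|a|\le1$, and $|a|\le\delta$ on the support of $\mathfrak n$, then $|a|\le\delta^\theta$ on $\Lie(1)$.
\end{lemma}

\pf The measure has bounded $s'$-energy, for a fixed $s'\in(k-1,s)$. For $k\ge2$ we use the slicing theorem [Ma], Ch.10. It gives a family of parallel lines, of measure $\ge c$, which meet the support in sets of logarithmic capacity $\ge c$. For $k=1$ the support itself has such a capacity.

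The two constants theorem on the complexified lines gives $|a|\le\delta^c$ on a subset of $B_3$ of volume $\ge c$. Every point of $B_3$ lies on a line that meets this subset in length $\ge c$. A second application gives $|a|\le\delta^c$ on $B_3$. A third one, on the lines $y+\C v$, gives the claim. \qed

\subsection{Growth of the Gap Width}

\begin{proposition}\label{grow}\textbf{(Conditional Growth Estimate)} \, There are $c_0\in(0,1/10)$ and $C_0$ with the following property. For all $K\ge1$ and large $T$, for all sufficiently small $\ve$, and for $H$ sufficiently close to $\CC$, the assumption
\begin{equation}\label{doub}
g(c_0)\le K\cdot g(1)<\infty
\end{equation}
implies:
\begin{enumerate}
\item $g(t)\le C_0\,g(c_0)\log(1/t)$ for $t\in[e^{-T},c_0]$.
\item $\mathcal H^s_\infty(\Sigma_*\cap\overline{B_t})<m\cdot t^s$ for $t=e^{-T}$. Here $s\in(k-1,k]$ and $m>0$ are given in advance, and $T\ge T(n,s,m)$.
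\end{enumerate}
\end{proposition}

\pf Set $c_0=e^{-3}c_1$ and $t_*=c_1e^{-T}/100$. We choose $\eta=\eta(K)$ below. With $\Delta=-\log(1-4\eta)$ we define
\[t_i=c_1e^{-i\Delta},\qquad N_i=3\log(1/h(t_i)),\qquad G_i(l)=-\log\sup_{\Lie(t_l)}|a^{t_i}|\quad(l\ge i+1).\]
The function $G_i$ is concave and non-decreasing, by the three circles theorem on the complex lines through $0$.

Only boundedly many $i$ occur. If $\sigma(t_i)=0$, we define $h(t_i)$ using an arbitrarily small $\sigma>0$. The proofs of Proposition \ref{par} and Lemma \ref{rc} apply unchanged, and (1) will exclude this case.

Set $m_i=G_i(i+1)$ and $d_i=G_i(i+2)-m_i$. Proposition \ref{par} says
\begin{equation}\label{chain}
m_i,\,N_{i+1}\ge N_i-O(1),\qquad N_{i+1}\ge\min\{m_i,\,pN_i\}-\kappa N_i .
\end{equation}
It also says that $G_{i+1}(l)=G_i(l)+o(1)$, for $l\ge i+2$, whenever one of the two sides is at most $(1+19\kappa)N_i$.

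\textbf{Step 1 (A Starting Radius)} \, Lemma \ref{rc} gives $N_0\ge3c_1g(1)$. For $t_i\ge c_0$ we have $N_i\le3g(c_0)\le3Kg(1)$. We choose $\eta$ so small that $(1+\kappa)^{1/(4\Delta)}>K/c_1$. Then there is an $i_0\le1/\Delta$ with $N_{i_0+2}\le(1+\kappa)N_{i_0}$.

By (\ref{chain}), both $m_{i_0}$ and $m_{i_0+1}$ are at most $(1+3\kappa)N_{i_0}$. Hence
\begin{equation}\label{tight}
m_i\le(1+6\kappa)N_i,\qquad d_i\le4\kappa N_{i_0}+o(1)
\end{equation}
holds for $i=i_0$.

\textbf{Step 2 (Monotonicity)} \, If (\ref{tight}) holds for $i$, concavity gives $G_i(i+3)\le m_i+2d_i\le(1+15\kappa)N_i$. So we may pass from $G_i$ to $G_{i+1}$ at $l=i+2$ and $l=i+3$. We get
\[m_{i+1}=m_i+d_i+o(1),\qquad d_{i+1}\le d_i+o(1).\]
By (\ref{chain}), $m_{i+1}\le N_{i+1}+\kappa N_i+d_i+o(1)$. Thus (\ref{tight}) holds for $i+1$, and so for all later indices. In particular
\begin{equation}\label{slope}
d_i\le m_i/(i-i_0)+o(1).
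\end{equation}

\textbf{Step 3 (Proof of (1))} \, At the last $i$ with $t_i\ge c_0$, we have $m_i\le4g(c_0)$ and $d_i\le4\Delta g(c_0)$. By Step 2, all later indices satisfy $N_i\le m_i+O(1)\le5g(c_0)\log(1/t_i)$. Lemma \ref{rc} turns this into (1).

\textbf{Step 4 (Proof of (2))} \, Let $t=e^{-T}$ and let $i$ be the last index with $t_{i+1}\ge20t$. Write $a=a^{t_i}$ and $h=h(t_i)$. By concavity and (\ref{slope}),
\begin{equation}\label{low}
\sup_{\Lie(20t)}|a|\le e^{-m_i},\qquad\sup_{\Lie(t)}|a|\ge e^{-(1+20/T)m_i}.
\end{equation}
Let $Y$ be the closed $h$-neighborhood of the projection of $\Sigma_*\cap\overline{B_t}$ to $\R^k$. Proposition \ref{par}(4), the Cauchy estimate and (\ref{tight}) give
\[|a|\le2h^{3p}\le e^{-(1+10\kappa)m_i}\quad\text{on }Y.\]

Assume (2) fails. Then Frostman's lemma gives a measure of mass $\ge cmt^s$ on $\Sigma_*\cap\overline{B_t}$ which assigns at most $r^s$ to each ball of radius $r$. This set lies within $Ch$ of a graph with Lipschitz constant less than one. We project the measure, mollify it at the scale $h$, rescale by $1/t$ and normalize. The result is a measure on $Y/t$ as in Lemma \ref{prop}, with $M=M(n,s,m)$. Hence
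\[\sup_{\Lie(t)}|a|\le e^{-(1+10\kappa\theta)m_i}.\]
For $T>2/(\kappa\theta)$ this contradicts (\ref{low}). \qed

Now we show that (\ref{doub}) can only fail when there are no gaps.

\begin{proposition}\label{alt}\textbf{(Gap Alternative)} \, There is a $K_*(n)$ so that, for small $\ve$ and for $H$ sufficiently close to $\CC$,
\[\text{either}\quad\sigma(1/2)=0,\qquad\text{or}\quad g(0.7c_0)\le K_*\cdot g(0.7)<\infty .\]
\end{proposition}

\pf Let $K_1(n)$ be large and set $\iota=1/(4K_1)$. Let $H$ be within $\delta_0^2$ of $\CC$, so that $\sigma(1)\le\delta_0$. Set $\delta_{j+1}=\delta_j^{K_1}$ and $g_j=\log(1/\delta_j)$. We define $R_0=1$ and
\[R_{j+1}:=\sup\{R\le R_j-\delta_j^\iota\mid\sigma(R)\le\delta_{j+1}\},\qquad e_j:=R_j-R_{j+1}.\]
If there is no such $R$, we set $R_{j+1}=0$.

\textbf{Step 1 (The Cylinders Do Not Drift)} \, For $|y|\le R_{i+1}$ we apply (\ref{decay}) on the rescaled ball of radius $\delta_i^\iota/2$ over $y$. At the scales $r\in[\delta_i^{1/2},\delta_i^{2\iota}]$, it shows that $H$ is close to moved cylinders, with an error $O(\delta_i^{\iota/10})$. Their total rotation over this range obeys the same bound.

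Since $\delta_{i+1}^{2\iota}=\delta_i^{1/2}$, these ranges are adjacent. The errors add up to $o(1)$. So, for $|y|\le R_j$ and $\delta_j^{2\iota}\le\ell\le1/100$, the rescaling of $H$ by $1/\ell$ around its center over $y$ is $o(1)$-close to $\CC$ on an annular piece.

By compactness and unique continuation, it is $o(1)$-close to $\CC$ in all of $B_{100}$. This is uniform in $j$, $y$ and $\ell$. Thus Proposition \ref{grow} applies to all these rescalings.

\textbf{Step 2 (Chains of Balls)} \, For a ball $B\subset\R^k$ of such a radius $\ell$, let $g(tB)$ denote $g(t)$ for the corresponding rescaling. Proposition \ref{grow}(1), with $K=K_1^2$, gives
\[g(c_0B)\ge\min\big\{K_1^2\,g(B),\ g(\tfrac14c_0B)/C_1\big\}.\]

Assume $R_{j+2}\ge c_0/2$. Set $D=e_j+e_{j+1}$ and $\ell=c_0D/100$. Then $g(B)\ge g_j/2$ for the balls inside $B_{R_j}$, and $g(B)\ge K_1^2g_j/2$ for the balls inside $B_{R_{j+2}}$.

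We start from a ball of the second kind and move its center radially in steps of length $c_0\ell/2$. We reach any $y$ with $|y|\le R_j-D/10$ after at most $n_0=n_0(c_0)$ steps. We now fix $K_1=4C_1^{n_0}$. This is possible since $C_1$ is independent of $K$. Then $\sigma(R_j-D/10)\le\delta_{j+1}$. Therefore
\begin{equation}\label{nine}
e_j=\delta_j^\iota\qquad\text{or}\qquad e_{j+1}\ge9e_j .
\end{equation}

\textbf{Step 3 (Conclusion)} \, Once the second case in (\ref{nine}) occurs, it persists as long as $R_{j+2}\ge c_0/2$. So, if all $R_j\ge c_0/2$, then all $e_j=\delta_j^\iota$. Their sum is $o(1)$, and hence $\sigma(1/2)=0$.

Otherwise, let $j$ be the first index with $R_{j+2}<c_0/2$. By (\ref{nine}), $\sum_{i<j}e_i\le e_j/8+o(1)$. Thus $R_j>3/4$ and $g(0.7)\ge g_j$. On the other hand $\sigma(0.7c_0)>\delta_{j+2}$, since otherwise $R_{j+2}\ge0.7c_0-o(1)$. This is the second alternative, with $K_*=K_1^2$. \qed

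\subsection{Proof of Theorem 1}

Assume the theorem fails. The points without a tangent cone that splits off $\R^k$ form a set of dimension $\le k-1$, cf.\ [Si4]. Every other point of $\Sigma\setminus\Sigma^{ex}$ has the density of one of the two quadratic cones.

Hence there are an $s\in(k-1,k]$ and a set $Q\subset\Sigma\setminus(\Sigma^{an}\cup\Sigma^{ex})$ with $\mathcal H^s(Q)>0$, on which the density has a constant value $\Theta$. We may assume that $H$ is a minimizing boundary near $Q$. The upper density theorem for $\mathcal H^s_\infty$, [Si1], 3.6, gives a point $X\in Q$, radii $r_i\to0$ and an $m=m(s)>0$ with
\begin{equation}\label{thick}
\mathcal H^s_\infty(Q\cap B_{r_i}(X))\ge m\cdot r_i^s .
\end{equation}

A subsequence of $r_i^{-1}(H-X)$ converges to a tangent cone. By (\ref{thick}) and the upper semicontinuity of the density, its points of density $\ge\Theta$ have positive $\mathcal H^s$-measure. These points form the linear space of translations that preserve the cone. So the cone splits off $\R^k$. As $X\notin\Sigma^{ex}$, it is a rotated copy of a quadratic cylinder $\CC$.

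We fix $T=T(n,s,m)$, $K=2K_*$ and then $\ve$. We rotate $H$ and rescale it around $X$ so that $r_i$ becomes $0.7e^{-T}$. For large $i$, the result is as close to $\CC$ as we wish, on any fixed ball. We apply Proposition \ref{alt}.

In its first alternative, Lemma \ref{rc} shows that $X\in\Sigma^{an}$. This is excluded by the choice of $Q$.

In its second alternative, the further rescaling by $1/0.7$ satisfies (\ref{doub}). Then Proposition \ref{grow}(2) contradicts (\ref{thick}). \qed

\end{document}
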